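\documentclass[a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tN}{\widetilde{N}}
\DeclareMathOperator{\erfc}{erfc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}

\begin{document}
\title{Large gap asymptotics on smooth domains\\ in the random normal matrix model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

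\begin{abstract}
We study the probability that an open set $U$ in the bulk contains no eigenvalue of an $n\times n$ random normal matrix. The boundary of $U$ is smooth, its topology is arbitrary, and no symmetry is required of $U$ or of the potential. We show that this probability equals
\[
\exp\Big(C_1n^2+C_2n\log n+C_3n+C_4\sqrt n+C_5\log n+C_6+\mathcal F_n+\bigO(n^{-1/2})\Big)
\]
and we compute every term. The coefficient $C_5$ is one third of the Euler characteristic of $U$, the constant $C_6$ contains the determinant of a Dirichlet Laplacian, and $\mathcal F_n$ is the logarithm of a Riemann theta function. Without rotation invariance, only $C_1$ was known. For centered annuli we recover a theorem of Charlier and lower its error from $\bigO(n^{-1/12})$ to the order that he predicted.
\end{abstract}

\section{Introduction and statement of results}

Let $z_1,\dots,z_n\in\C$ be random points with joint density
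\begin{equation}\label{density}
\frac1{n!Z_n}\prod_{j<k}|z_k-z_j|^2\prod_{j=1}^n|z_j|^{2\alpha}e^{-nQ(z_j)},\qquad \alpha>-1,
\end{equation}
where $Q:\C\to\mathbb R$ is continuous and $\liminf_{z\to\infty}Q(z)/(2\log|z|)>1$. For large $n$ the points follow the equilibrium measure $\mu$ of $Q$, whose support we call $S$. This paper concerns the gap probability
\[
\cP_n(U)=\mathbb P\big(\#\{j:z_j\in U\}=0\big)
\]
of a fixed set $U$ in the interior of $S$.

For the Ginibre process ($Q=|z|^2$, $\alpha=0$) and a centered disk, Forrester \cite{For} found the first four terms of $\log\cP_n$. Charlier \cite{Ch1} treated $Q=|z|^{2b}$ and unions of centered annuli. He reached the term of order $1$ and discovered that it oscillates according to a Jacobi theta function. His error term is $\bigO(n^{-1/12})$, and he predicted that $\bigO(n^{-1/2})$ holds. Other radial potentials were studied in \cite{AFLS}, and Noda \cite{Noda} recently obtained the expansion for smooth radial potentials and a centered disk, disk complement or annulus, with error $\bigO(n^{-1/12}(\log n)^3)$. These works rest on a product formula for $\cP_n$, which requires both $Q$ and $U$ to be rotation invariant.

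For other shapes, the coefficient of $n^2$ was determined by Adhikari and Reddy \cite{AR}, Adhikari \cite{A} and Charlier \cite{Ch2}. We know of no result on the next terms, even for an ellipse in the Ginibre process. Two related results without symmetry are the local universality at hard edges, proved by Cronvall and Wennman \cite{CW}, and the free energy of a gas confined to a Jordan domain with zero potential, studied by Johansson and Viklund \cite{JV}.

\medskip
We work under the following assumptions.
\begin{enumerate}
\item[(A1)] $U$ is a bounded open set with $C^\infty$ boundary $\Gamma$, and $\overline U$ lies in the interior of $S$.
\item[(A2)] $Q$ is $C^\infty$ and $\Delta Q>0$ near $\overline U$, where $\Delta=\partial_x^2+\partial_y^2$. If $\alpha\ne0$, then $0\notin\overline U$.
\end{enumerate}
The answer is best expressed in the metric
\[
g=e^{2\rho}|dz|^2,\qquad e^{2\rho}=\tfrac14\Delta Q,
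\]
which is Euclidean for the Ginibre process. The area element $dA$, the arclength $ds$, the area $|U|$, the length $|\Gamma|$, the gradient $\nabla$ and the outward normal derivative $\partial_t$ all refer to $g$. Let $K$ be the Gaussian curvature, $k$ the geodesic curvature of $\Gamma$ (positive for a Euclidean disk), and $\chi$ the Euler characteristic of $U$. Let $\det\Delta_U$ be the zeta-regularized determinant of $-\Delta_g$ on $U$ with Dirichlet conditions. Define $u$, $\sigma$ and $\psi$ by
\[
\Delta_gu=-4,\quad u|_\Gamma=0;\qquad \sigma=-\tfrac12\partial_tu|_\Gamma;\qquad \Delta_g\psi=-K,\quad\psi|_\Gamma=-\log\sigma .
\]
By Hopf's lemma $\sigma>0$. The measure $\sigma\,ds/2\pi$ is the balayage of $\mu|_U=dA/\pi$.

Let $\Gamma_1,\dots,\Gamma_p$ be the inner boundary curves of the components of $U$. Let $h_j$ be harmonic in $U$, with boundary values $1$ on $\Gamma_j$ and $0$ elsewhere. Put $\nu_j=\partial_th_j$ and
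\[
B_{ij}=\int_U\nabla h_i\cdot\nabla h_j\,dA,\qquad
\theta(x)=\sum_{m\in\mathbb Z^p}e^{2\pi i\,m\cdot x-\frac\pi2m\cdot Bm},\qquad
x[f]=\Big(-\frac1{4\pi}\oint_\Gamma f\nu_j\,ds\Big)_{j=1}^p .
\]
Thus $\theta$ is the Riemann theta function with period matrix $iB/2$, and $\theta=1$ if $p=0$. It is positive on $\mathbb R^p$, because Poisson summation gives
\begin{equation}\label{poisson}
\theta(x)=\det(B/2)^{-1/2}\sum_{m\in\mathbb Z^p}e^{-2\pi(m-x)\cdot B^{-1}(m-x)}.
\end{equation}
Finally, for $i=1,2$, let $\gamma_i$ be the constant term in the large $Y$ expansion of $\int_{-\infty}^Y\mathfrak g_i(y)dy$, where
\[
\mathfrak g_1(y)=\log\big(\tfrac12\erfc y\big),\qquad
\mathfrak g_2(y)=2y\,\mathfrak g_1(y)+\frac{e^{-y^2}(1-5y^2)}{3\sqrt\pi\,\erfc y}.
\]
These two numbers are the regularized integrals that appear in \cite{Ch1}.

\begin{theorem}[Smooth holes in the bulk]\label{main}
Assume (A1) and (A2). As $n\to+\infty$,
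\begin{equation}\label{expansion}
\log\cP_n(U)=C_1n^2+C_2n\log n+C_3n+C_4\sqrt n+C_5\log n+C_6+\mathcal F_n+\bigO(n^{-1/2}),
\end{equation}
where
\begin{align*}
C_1&=-\frac1{2\pi}\int_Uu\,dA,\qquad C_2=-\frac{|U|}{2\pi},\\
C_3&=\frac{|U|}\pi\big(1-\log\sqrt{2\pi}\big)-\frac1{2\pi}\oint_\Gamma\sigma\log\sigma\,ds+\frac1{4\pi}\int_UKu\,dA,\\
C_4&=\frac{\gamma_1}{\sqrt2\,\pi}|\Gamma|,\qquad C_5=\frac\chi3,\\
C_6&=-\frac12\log\det\Delta_U+\frac1{8\pi}\int_U\big(|\nabla\psi|^2-2K\psi\big)dA+\frac1{4\pi}\oint_\Gamma\Big(k\log\sigma+\frac2\sigma\Big)ds\\
&\quad-\Big(2\gamma_2+\frac98\Big)\frac1{2\pi}\oint_\Gamma k\,ds+\chi\Big(\frac{\log2}6-\frac1{12}-2\zeta_R'(-1)\Big),\\
\mathcal F_n&=\log\theta(x_n),\qquad x_n=x\big[nQ-2\alpha\log|z|+\rho+\log\sigma\big],
\end{align*}
and $\zeta_R$ is the Riemann zeta function.
\end{theorem}

\begin{remark}[Annuli and disks]\label{radial}
Let $Q=|z|^{2b}$ and $U=\{r_1<|z|<r_2\}$ with $0<r_1<r_2<b^{-1/(2b)}$. Put
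\[
\Lambda=\log\frac{r_2}{r_1},\qquad t_*=\frac{r_2^{2b}-r_1^{2b}}{2\Lambda},\qquad m_1=t_*-br_1^{2b},\qquad m_2=br_2^{2b}-t_* .
\]
Then $K=0$ and $B=2\pi/\Lambda$. The circle $|z|=r_i$ has length $2\pi br_i^b$ and total curvature $(-1)^i2\pi b$, and $\sigma=m_i/(br_i^b)$ on it. By \cite{W} and the Polyakov--Alvarez formula,
$\det\Delta_U=\frac\Lambda\pi e^{-(1+b^2)\Lambda/6}\prod_{j\ge1}(1-e^{-2j\Lambda})^2$. Hence $x_n=nt_*-\alpha-\frac12+\frac1{2\Lambda}\log\frac{m_2}{m_1}$ and
\[
C_6=\frac12\log\frac\pi\Lambda+\frac{1-2b^2}{12}\Lambda+\frac{b^2r_1^{2b}}{m_1}+\frac{b^2r_2^{2b}}{m_2}+\frac{\log^2(m_2/m_1)}{4\Lambda}-\sum_{j\ge1}\log(1-e^{-2j\Lambda}).
\]
For the Ginibre process and $U=\{|z|<r\}$ with $r<1$, we have $\sigma=r$ and, by \cite{W},
\[
\log\det\Delta_U=-\tfrac13\log r-2\zeta_R'(-1)-\tfrac5{12}-\tfrac12\log\pi-\tfrac16\log2 .
\]
Hence $C_6=\frac23\log r+\frac14\log(2\pi)-\zeta_R'(-1)-2\gamma_2$. In both cases these values, and those of $C_1,\dots,C_5$, agree with \cite[Theorems 1.1 and 1.7]{Ch1}. Those theorems therefore give \eqref{expansion}, with error $\bigO(n^{-1/12})$, for centered disks and annuli in the Ginibre process. We use this fact to fix some absolute constants.
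\end{remark}

\begin{remark}
Theorem \ref{main} contains \cite[Theorem 1.1]{Ch1} for all values of its parameters, with the predicted error term. It does not cover holes with corners, holes that meet $\partial S$, or holes containing a point where (A2) fails. We do not compute the term of order $n^{-1/2}$.
\end{remark}

\paragraph{Method of proof.}
We deform the hole. The derivative of $\log\cP_n$ is an integral over $\Gamma$ of the one-point function of the conditioned process. This function is determined by two operators on $\Gamma$: the Szeg\H o projection of $U$, and the boundary value of the Bergman kernel of $\C\setminus\overline U$. Section \ref{sec:loc} shows that the latter is pseudodifferential, and deduces that $\cP_n(U)$ essentially depends only on the weight near $\overline U$. Section \ref{sec:def} shows that both sides of \eqref{expansion} change in the same way under deformations. This leaves one constant for each topological type, which Section \ref{sec:const} evaluates using the covering $z\mapsto z^m$.

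Several ideas have earlier sources. Logarithmic terms proportional to $\chi$ were predicted for Coulomb gases in \cite{JMP}. Variations of the domain and determinants of Laplacians appear in the formal expansion of the soft edge free energy in \cite{ZW}. Szeg\H o kernels were found at rotation-invariant hard walls in \cite{ACC}. Localization by $\bar\partial$-estimates is a standard tool for this model, see e.g.\ \cite{AHM}.

\section{Preliminaries}

We write $\ell=\log\sigma$, $X=\C\setminus\overline U$, $D=-i\partial_s$ and $\langle\xi\rangle=(1+\xi^2)^{1/2}$. Subscripts $s,t$ denote derivatives, and we often omit $ds$ and $dA$ from integrals.

\paragraph{Weights.} We use two kinds of weights $e^{-\varphi}$, each with a space $H\subset L^2(e^{-\varphi}d^2z)$.
\begin{enumerate}
\item[(a)] $\varphi=nQ-2\alpha\log|z|$ is as in Theorem \ref{main}, and $H$ consists of the polynomials of degree $<n$.
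\item[(b)] \emph{Model weights}: $n$ is a large real number, $\varphi\in C^\infty(\C)$ and $\Delta\varphi=4ne^{2\rho}$. Here $\rho$ may depend on $n$, but it stays bounded in $C^\infty$ on compact sets. The space $H$ consists of all entire functions in $L^2(e^{-\varphi})$, and $U$ is any smooth bounded open set.
\end{enumerate}
In both cases let $\cP_n(U)=\det(I-1_U\mathsf P_H1_U)>0$, where $\mathsf P_H$ is the orthogonal projection onto $H$. In case (a) this is the gap probability. Let $\Phi_n(U)$ be the sum of the explicit terms in \eqref{expansion}, with $g=e^{2\rho}|dz|^2$ and $x_n=x[\varphi+\rho+\ell]$, and put
\[
\cE_n(U)=\log\cP_n(U)-\Phi_n(U).
\]
Our estimates are uniform for $\rho$ in bounded sets and $U$ in compact smooth families. For $\Omega=U$ or $X$, let $A^2(\Omega)$ be the space of holomorphic functions in $L^2(\Omega,e^{-\varphi})$. In case (a), elements of $A^2(X)$ are also required to be $\bigO(z^{n-1})$ at infinity.

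\begin{lemma}\label{dbar}
If $G\in L^2$ is supported in a small fixed neighborhood of $\overline U$, then $\bar\partial F=G$ has a solution on $\C$ with $\|F\|\le C\|G\|$ in $L^2(e^{-\varphi})$. In case (a) one can take $F=\bigO(z^{n-1})$ at infinity.
\end{lemma}
\begin{proof}
Case (b) is \cite[Lemma 4.4.1]{Hor}. In case (a), \cite[Theorem I.1.3]{ST} provides a subharmonic $\check Q$ with $\check Q\le Q$ a.e., $\check Q=Q$ a.e.\ on $S$, and $\check Q=2\log|z|+\bigO(1)$ at infinity. Let $\phi=(n-2-|\alpha|)\check Q+2\max(-\alpha,0)\log|z|$. By \cite[Theorem 4.4.2]{Hor} there is a solution with
\[
\int|F|^2e^{-\phi}(1+|z|^2)^{-2}d^2z\le\int|G|^2e^{-\phi}d^2z .
\]
This forces $F=\bigO(z^{n-1})$. Moreover $e^{-\varphi}\le Ce^{-\phi}(1+|z|^2)^{-2}$ on $\C$, and $e^{-\phi}\le Ce^{-\varphi}$ near $\overline U$.
\end{proof}

\paragraph{Coordinates near $\Gamma$.} Let $s$ be arclength, with $U$ on the left, and let $t$ be the signed distance to $\Gamma$, positive in $X$. Then $g=dt^2+a^2ds^2$ with $a_{tt}=-Ka$, so that $a=1+kt-\frac12Kt^2+\bigO(t^3)$. We represent a function $F$ by
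\[
f=a^{1/2}Fe^{-\varphi/2-\rho-i\beta},\qquad\text{where }\ \beta_t=-a^{-1}(\varphi/2+\rho)_s .
\]
Then $|F|^2e^{-\varphi}d^2z=|f|^2ds\,dt$. Since $\Delta_g(\varphi/2+\rho)=2n-K$, the Cauchy--Riemann operator $\partial_t-a^{-1}D$ becomes $\partial_t-\cA$, where
\begin{equation}\label{A}
\cA=a^{-1/2}\Big(D-\Sigma_\beta-2n\int_0^ta\,dt-\frac{a_t-k}2\Big)a^{-1/2},\qquad
\Sigma_\beta=\Big(\frac{\varphi_t}2+\rho_t-\frac k2-\beta_s\Big)\Big|_{t=0}.
\end{equation}
The operator $\cA$ is symmetric in $L^2(ds)$. The real function $\beta(s,0)$ is at our disposal. It may be multivalued, so $f$ is periodic on each curve only up to a unimodular constant. We use two choices.

In the \emph{first gauge}, $\Sigma_\beta=0$. To define the second, let $\omega$ be the harmonic function in $U$ equal to $\varphi+\rho+\ell$ on $\Gamma$, let $\tilde\omega$ be its conjugate, and put
\[
\Psi=\varphi+\rho-\omega=\psi-nu,\qquad \Sigma=\tfrac12\Psi_t=n\sigma+\tfrac12\psi_t .
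\]
In the \emph{second gauge}, $2\beta(s,0)=\tilde\omega-\arg z_s$. Since $|z_s|=e^{-\rho}$ and $(\arg z_s)_s=k-\rho_t$ on $\Gamma$, we get $\Sigma_\beta=\Sigma$ and
\begin{equation}\label{hardy}
\sigma^{-1/2}f=Fe^{-(\omega+i\tilde\omega)/2}z_s^{1/2}\qquad\text{on }\Gamma.
\end{equation}
One passes from the first gauge to the second by multiplying by $e^{i\int\Sigma\,ds}$.

An operator on $\Gamma$ is \emph{negligible} if its kernel is smooth and every derivative of the kernel is $\bigO(n^{-\infty})$. This notion is the same in both gauges. The operator $\Op(q)$ acts on each curve separately, by $e^{i\eta s}\mapsto q(s,\eta)e^{i\eta s}$. We use the standard symbol calculus and G\aa rding's inequality, see \cite{Zw}.

\paragraph{The Szeg\H o projection.} Let $U$ be connected and $x\in\mathbb R^p$. Consider the multivalued holomorphic functions $F$ in $U$, smooth up to $\Gamma$, that are multiplied by $e^{-2\pi ix_j}$ after a counterclockwise turn around $\Gamma_j$. Let $\Pi_x$ be the orthogonal projection in $L^2(\Gamma,ds)$ onto the closed span of the functions $Fz_s^{1/2}$. For $F$ holomorphic in $U$, the functions \eqref{hardy} span the range of $\Pi_{x_n}$. Let $G$ be the Dirichlet Green function of $-\Delta_g$ in $U$.

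\begin{lemma}[{\cite[Chapters II and VI]{Fay}; see also \cite{Hej}}]\label{fay}
The kernel of $\Pi_x$ is smooth off the diagonal and depends smoothly on $x$. Near the diagonal,
\[
\Pi_x(s,s')=\frac i{2\pi}\,\frac{E(s,s')}{s-s'+i0},\qquad
E(s,s')=\frac{\theta\big(x-\frac i2\int_{s'}^s\nu\big)}{\theta(x)}\,\frac{s-s'}{\mathsf E(s,s')},
\]
where $\mathsf E$ is the prime form of the Schottky double of $U$ in the coordinate $s$. It is antisymmetric, $\mathsf E\sim s-s'$ at the diagonal, and $\partial_s\partial_{s'}\log\mathsf E=\pi\,\partial_t\partial_{t'}G$.
\end{lemma}

In particular, $\Pi_x$ differs from the projection onto nonnegative frequencies by a kernel that is bounded in $C^\infty$, uniformly in $x$. Put $d=s-s'$ and define $T_0$ by $\pi\partial_t\partial_{t'}G=d^{-2}-2T_0+\bigO(d)$. With coefficients evaluated at $(s+s')/2$, we then have
\begin{equation}\label{JT}
\log E=-iJd-Td^2+\bigO(d^3),\qquad J=\tfrac12\nu\cdot\nabla_x\log\theta,\qquad T=T_0+\tfrac18(\nu\cdot\nabla_x)^2\log\theta .
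\end{equation}

\paragraph{Variations.} Let $U_\lambda$ be a smooth family of domains with outward normal velocity $v$. A dot denotes the $\lambda$-derivative, taken along normal trajectories for functions on $\Gamma$. We recall that
\begin{equation}\label{var1}
(ds)^{\displaystyle\cdot}=vk\,ds,\qquad (k\,ds)^{\displaystyle\cdot}=-(v_{ss}+Kv)\,ds .
\end{equation}
Suppose that $\Delta_gW=\mathsf b$ in $U_\lambda$, with $\mathsf b$ independent of $\lambda$. Then $\partial_\lambda W$ is harmonic and equals $\dot W-vW_t$ on $\Gamma$, so Green's formula gives
\begin{equation}\label{var2}
\frac d{d\lambda}\int_U\big(|\nabla W|^2+2\mathsf bW\big)=\oint v\big(W_s^2-W_t^2+2\mathsf bW\big)+2\oint W_t\dot W .
\end{equation}
In particular $\dot B_{ij}=-\oint v\nu_i\nu_j$.

\begin{lemma}\label{vardet}
We have $\displaystyle\pi\frac d{d\lambda}\log\det\Delta_U=\oint v\Big(2T_0-\frac{k^2}{12}+\frac K4\Big)$.
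\end{lemma}
\begin{proof}
First let $U$ be simply connected. Write $g=e^{2W}g_0$, where $g_0$ is the flat metric of the unit disk, pulled back by a Riemann map. Then $\Delta_gW=-K$ and $k=W_t+e^{-W}$. The angle $\phi$ on the unit circle satisfies $\phi_s=e^{-W}$, and
$\pi\partial_t\partial_{t'}G=\phi_s(s)\phi_s(s')/\big(4\sin^2\frac{\phi(s)-\phi(s')}2\big)$. Hence $24T_0=2W_{ss}+W_s^2-e^{-2W}$. The Polyakov--Alvarez formula \cite{OPS} reads
\begin{align*}
12\pi\log\det\Delta_U&=\mathrm{const}-\int_U|\nabla W|^2-\oint\big(2We^{-W}+3W_t\big)\\
&=\mathrm{const}+\int_U\big(|\nabla W|^2-2KW\big)-\oint k(2W+3).
\end{align*}
Since $\oint e^{-W}=2\pi$, we have $\oint e^{-W}\dot W=\oint vke^{-W}$. By \eqref{var1} and \eqref{var2}, the derivative of the last line is therefore
\[
\oint v\big(W_s^2+2W_{ss}-W_t^2-2ke^{-W}+3K\big)=\oint v\big(24T_0-k^2+3K\big).
\]

For general $U$, Hadamard's formula for the Dirichlet heat kernel $\mathsf p_\tau$ \cite{Oz} states that
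$\frac d{d\lambda}\Tr\mathsf p_\tau=\tau\oint v\,\partial_t\partial_{t'}\mathsf p_\tau(s,s)$. Thus the derivative of $\log\det\Delta_U$ is linear in $v$, and we may assume that $v$ is supported on a short arc. Take a smooth simply connected $U'\subset U$ that coincides with $U$ near this arc. Near the arc, the two heat kernels differ by $\bigO(\tau^\infty)$ in $C^\infty$ as $\tau\to0$. Integrating against $d\tau/\tau$ gives
\[
\pi\frac d{d\lambda}\log\frac{\det\Delta_U}{\det\Delta_{U'}}=-\pi\oint v\,\partial_t\partial_{t'}(G_U-G_{U'})(s,s)=2\oint v\big(T_0^U-T_0^{U'}\big),
\]
which reduces the claim to the first case.
\end{proof}

\section{Proof of Theorem \ref{main}: localization}\label{sec:loc}

If $\partial_tf=\cA f$, then $\partial_t\langle f,\tilde y\rangle=\langle f,(\partial_t+\cA)\tilde y\rangle$ in $L^2(ds)$. Hence each $F\in A^2(X)$ has a distributional boundary value $R_XF=f|_{t=0}$, given by
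\begin{equation}\label{trace}
\langle R_XF,y\rangle=-\iint_{t>0}f\,\overline{(\partial_t+\cA)\tilde y}\,ds\,dt .
\end{equation}
Here $\tilde y$ is any smooth extension of $y\in C^\infty(\Gamma)$ supported near $\Gamma$. We define $R_U$ likewise and put $N_\Omega=R_\Omega R_\Omega^*$. Let $L(\zeta)=\mathfrak g_1(-\zeta/\sqrt2)$ and $\langle\eta\rangle_n=(n+\eta^2)^{1/2}$.

\begin{lemma}\label{symbol}
In the first gauge, $N_X=\Op(q)$ up to a negligible operator, where $q$ depends only on $n$ and on $g$ near $\Gamma$. For all $M,i,j$,
\[
\partial_s^i\partial_\eta^j\Big(q-\sum_{l<M}n^{\frac{1-l}2}q_l\big(s,\eta/\sqrt n\big)\Big)=\bigO\big(\langle\eta\rangle_n^{1-M-j}\big).
\]
Each $q_l(s,\zeta)$ is a symbol of order $1-l$ that decreases rapidly as $\zeta\to+\infty$. Moreover
\[
q_0=2L',\qquad q_1=k\kappa_1,\qquad \re q_2=k^2\kappa_2+K\kappa_3,
\]
with universal real functions $\kappa_i(\zeta)$. There are absolute constants $c_*,c_{**}$ such that, as $y\to+\infty$,
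\begin{equation}\label{ints}
\begin{aligned}
\int_{-y}^\infty q_0&=y^2+\log(2\pi y^2)+\frac2{y^2}+\bigO(y^{-4}),&
\int_{-y}^\infty\kappa_1&=-y-\sqrt2\gamma_1-\frac3y+\bigO(y^{-3}),\\
\int_{-y}^\infty\kappa_2&=c_*\log y+c_{**}+\bigO(y^{-1}),&
\int_{-y}^\infty\kappa_3&=-2\gamma_2-\frac78+\bigO(y^{-2}),
\end{aligned}
\end{equation}
and these expansions may be differentiated. The operator $N_U$ has an analogous description, with leading symbol $\sqrt n\,q_0(-\eta/\sqrt n)$.
\end{lemma}
\begin{proof}
\emph{Step 1: an approximate solution.} We solve $(\partial_t-\cA)(\partial_t+\cA)(e^{i\eta s}b)=0$ to infinite order in $t>0$, with $b=1$ at $t=0$. Put $\varepsilon=n^{-1/2}$, $t=\varepsilon\tau$ and $\zeta=\varepsilon\eta$. Taylor expansion of \eqref{A} gives
$\varepsilon e^{-i\eta s}\cA e^{i\eta s}\sim\zeta-2\tau+\sum_{l\ge1}\varepsilon^l\cA_l$. Each $\cA_l$ is a combination of $\zeta\tau^l$, $\tau^{l+1}$, $\tau^{l-1}$ and $\tau^{l-1}D$ with smooth coefficients in $s$, and
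\begin{equation}\label{A12}
\cA_1=D+k(\tau^2-\zeta\tau),\qquad
\cA_2=k^2(\zeta\tau^2-\tau^3)+K\Big(\frac{\zeta\tau^2}2-\frac{2\tau^3}3+\frac\tau2\Big)-\frac\tau2(kD+Dk).
\end{equation}
Let $\cS^d$ be the class of functions on $\tau\ge0$ such that
$\tau^m\partial_\tau^r\partial_s^i\partial_\zeta^jb=\bigO(\langle\zeta\rangle^{d-m+r-j})$ for all indices. Then $\cA_l$ maps $\cS^d$ to $\cS^{d+1-l}$. The leading operator in our equation is, up to sign,
\[
\mathcal L=-\partial_\tau^2+(\zeta-2\tau)^2+2 .
\]
We claim that its Dirichlet inverse maps $\cS^{d+2}$ to $\cS^d$. This holds for $\mathcal L_0=-\partial_\tau^2+\langle\zeta\rangle^2$ by scaling, and $\mathcal L-\mathcal L_0=1-4\zeta\tau+4\tau^2$ preserves $\cS^d$. Iteration and asymptotic summation thus invert $\mathcal L$ modulo $\cS^{-\infty}$. The remaining error is removed by $\mathcal L^{-1}$, since the oscillator $\mathcal L\ge2$ is invertible on Schwartz functions with bounds polynomial in $\zeta$. This proves the claim.

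We can therefore solve recursively for $b\sim\sum\varepsilon^lb_l$, with $b_l\in\cS^{-l}$ and $b_l|_{\tau=0}=\delta_{l0}$. Note that $\varepsilon^l\langle\zeta\rangle^{-l}=\langle\eta\rangle_n^{-l}$. Sum this series asymptotically, cut it off at a small fixed $t$, and put
\[
\tilde y=\Op(b)y,\qquad \mathsf Wy=-(\partial_t+\cA)\tilde y .
\]
The symbol of $(\partial_t-\cA)\mathsf W$ is $\bigO(\langle\eta\rangle_n^{-\infty})$ with all derivatives. The symbol of $\mathsf W$ has an expansion $\sum\varepsilon^{l-1}w_l$ with $w_l\in\cS^{1-l}$. Let $q$ be this symbol at $t=0$, and $q_l=w_l|_{\tau=0}$. We have
\[
(\partial_\tau-\zeta)w_l=-2\tau w_l+\sum_{i=1}^l\cA_iw_{l-i}.
\]
For $\zeta\ge1$, the inverse of $\partial_\tau-\zeta$ on decaying functions lowers the order by one. Iterating this, and using induction on $l$, we get $w_l\in\cS^{-\infty}$ on $\zeta\ge1$.

\emph{Step 2: comparison with $N_X$.} By \eqref{trace}, $R_X^*y=\mathsf B\mathsf Wy$, where $\mathsf B$ is the orthogonal projection onto $A^2(X)$. An integration by parts gives
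\[
\langle N_Xy,y'\rangle=\langle\Op(q)y,y'\rangle+\langle(\partial_t-\cA)\mathsf Wy,\tilde y'\rangle-\langle(I-\mathsf B)\mathsf Wy,(I-\mathsf B)\mathsf Wy'\rangle .
\]
Lemma \ref{dbar} gives $\|(I-\mathsf B)\mathsf Wy\|\le C\|(\partial_t-\cA)\mathsf Wy\|$. So the last two terms are bounded by $C_Mn^{-M}\|y\|_{H^{-M}}\|y'\|_{H^{-M}}$ for every $M$, and they define a negligible operator. For $N_U$, replace $t$ by $-t$.

\emph{Step 3: the first coefficients.} The function $b_0$ is real and independent of $s$. By \eqref{A12}, $q_1$ is $k$ times a real function of $\zeta$, and $q_2$ is a combination of $k^2$, $K$ and $ik_s$ whose coefficients are real functions of $\zeta$. We may thus compute the $\kappa_i$ with $k$ and $K$ constant. Then $\cA$ acts on $e^{i\eta s}$ as a scalar $\mathfrak a(t)$, and as formal series in $\varepsilon$,
\[
b=q\,e^{-\int_0^t\mathfrak a}\int_t^\infty e^{2\int_0^{t'}\mathfrak a}\,dt',\qquad \frac1q=\int_0^\infty e^{2\int_0^t\mathfrak a}\,dt .
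\]
Hence $1/q_0=\int_0^\infty e^{2\zeta\tau-2\tau^2}d\tau$, which means $q_0=2L'$. With $m_j=q_0\int_0^\infty\tau^je^{2\zeta\tau-2\tau^2}d\tau$, we also get
\[
\kappa_1=q_0\big(\zeta m_2-\tfrac23m_3\big),\qquad \kappa_3=-q_0\big(\tfrac13\zeta m_3-\tfrac13m_4+\tfrac12m_2\big).
\]
Now $m_1=\frac\zeta2+\frac{q_0}4$, $m_{j+1}=\frac\zeta2m_j+\frac j4m_{j-1}$ for $j\ge1$, and $q_0^2=-2q_0'-2\zeta q_0$. It follows that
\begin{align*}
\kappa_1&=\tfrac16\big(\zeta q_0-(\zeta^2-1)q_0'\big)=\big(\zeta L-\tfrac16(\zeta^2-1)q_0\big)'-L,\\
\kappa_3&=\tfrac1{48}\big((\zeta^3+5\zeta)q_0'-(\zeta^2+3)q_0\big)=\big(\tfrac1{48}(\zeta^3+5\zeta)q_0-\zeta^2L\big)'-\sqrt2\,\mathfrak g_2(-\zeta/\sqrt2).
\end{align*}
Three of the formulas \eqref{ints} now follow from
$L(-y)=-\frac12y^2-\log(y\sqrt{2\pi})-y^{-2}+\frac52y^{-4}+\bigO(y^{-6})$. Finally, $\kappa_2$ has order $-1$, and by Watson's lemma it has an expansion in integer powers of $\zeta$ at $-\infty$. This gives the fourth.
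\end{proof}

\begin{lemma}\label{local}
Let $U_i$ be the components of $U$. For each $i$, let $\varphi_i$ be a model weight such that $\varphi-\varphi_i$ is the real part of a holomorphic function near $\overline{U_i}$. Then
\[
\cE_n(U;\varphi)=\sum_i\cE_n(U_i;\varphi_i)+\bigO(n^{-\infty}).
\]
\end{lemma}
\begin{proof}
The corresponding identity for $\Phi_n$ is exact, so we consider $\cP_n$. We have $\cP_n(U)=\det M$, where $M$ is the restriction of $I-1_U\mathsf P_H1_U$ to $A^2(U)$. The number $\langle MF,F\rangle$ is the squared distance from $(F,0)$ to $H$ in $A^2(U)\oplus A^2(X)$. By Weyl's lemma, $H$ consists of the pairs with equal boundary values. Hence the vectors $(R_U^*y,-R_X^*y)$ are dense in $H^\perp$, and
\[
\langle MF,F\rangle=\sup_{y\in C^\infty(\Gamma)}\big(2\re\langle R_UF,y\rangle-\langle Ny,y\rangle\big),\qquad N=N_U+N_X .
\]
Since $q_0(\zeta)+q_0(-\zeta)\ge c\langle\zeta\rangle$, the operator $N$ is elliptic, and $N\ge c\sqrt n$ by G\aa rding's inequality. Thus $M=\Xi^*\Xi$ with $\Xi=N^{-1/2}R_U$, and $V=\Xi M^{-1/2}$ is an isometry.

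Let $M'$ and $N'$ be the direct sums of the analogous operators for $(U_i,\varphi_i)$. Multiplication by zero-free holomorphic functions identifies the spaces $A^2(U_i)$ and the maps $R_{U_i}$ for the two weights. By Lemma \ref{symbol}, $N'-N$ is negligible, so $\Theta=N^{-1/2}(N'-N)N^{-1/2}$ has trace norm $\bigO(n^{-\infty})$. From $M'=\Xi^*(I+\Theta)^{-1}\Xi$ we conclude that
\[
\det M'=\det M\cdot\det\big(V^*(I+\Theta)^{-1}V\big)=\det M\cdot\big(1+\bigO(n^{-\infty})\big).\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{main}: deformation of the hole}\label{sec:def}

In this section $\varphi$ is a model weight and $U=U_\lambda$, $0\le\lambda\le1$, is a smooth family of connected domains. We take $J$ and $T$ from \eqref{JT} at $x=x_n$, and abbreviate
\begin{align*}
Z&=\Sigma+J-\frac k2+\frac1\sigma,\\
\mathcal V&=(\Sigma+J)^2+n\log(2\pi n)-2n+2n\ell-\sqrt{2n}\,\gamma_1k-\frac k\sigma+2T-\frac{\ell_s^2}4+\frac{\ell_{ss}}2-\Big(2\gamma_2+\frac78\Big)K .
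\end{align*}

\begin{lemma}\label{varPhi}
We have $\dot x_n=x[\dot\ell+2v\Sigma]$ and $\displaystyle-2\pi\dot\Phi_n=\oint v\Big(\mathcal V-\frac{k^2}{12}\Big)+\oint Z\dot\ell$.
\end{lemma}
\begin{proof}
Let $\mathcal I=\int_U\big(|\nabla\Psi|^2+2(4n-K)\Psi\big)$. Green's formula gives $\int|\nabla u|^2=4\int u$ and
$\int\nabla u\cdot\nabla\psi=\int Ku=2\oint\sigma\ell+4\int\psi$. Therefore
\begin{align}
\Phi_n={}&\frac{\mathcal I}{8\pi}+\frac1{4\pi}\oint\Big(k\ell+\frac2\sigma\Big)+\log\theta(x_n)-\frac12\log\det\Delta_U+\chi\Big(\frac{\log n}3+\mathrm{const}\Big)\nonumber\\
&-\frac1{2\pi}\Big\{\big(n\log(2\pi n)-2n\big)|U|-\sqrt{2n}\,\gamma_1|\Gamma|+\Big(2\gamma_2+\frac98\Big)\oint k\Big\}.\label{Phi}
\end{align}
The entries of $4\pi x_n$ are the fluxes of $\omega$ through fixed loops, and $\partial_\lambda\omega=-\partial_\lambda\Psi=\dot\ell+2v\Sigma$ on $\Gamma$. This gives $\dot x_n$. By \eqref{var1} and \eqref{var2},
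\begin{align*}
-\tfrac14\dot{\mathcal I}&=\oint v\big(\Sigma^2+2n\ell-\tfrac12K\ell-\tfrac14\ell_s^2\big)+\oint\Sigma\dot\ell,\\
-\frac12\frac d{d\lambda}\oint\Big(k\ell+\frac2\sigma\Big)&=\oint v\Big(\frac{K\ell+\ell_{ss}}2-\frac k\sigma\Big)+\oint\Big(\frac1\sigma-\frac k2\Big)\dot\ell .
\end{align*}
The variation of $\theta$ through $B$ is $\frac1{8\pi}\sum\dot B_{ij}\partial_i\partial_j\theta$. With \eqref{JT}, this yields
\[
-2\pi\frac d{d\lambda}\log\theta(x_n)=\oint v\big(2\Sigma J+J^2+2T-2T_0\big)+\oint J\dot\ell .
\]
Add these three identities, Lemma \ref{vardet}, and the derivative of the braces in \eqref{Phi}.
\end{proof}

We turn to $\cP_n$. The norm of $A^2(X)$ is equivalent on $H$ to the original norm. Differentiating the Fredholm determinant gives
\begin{equation}\label{hadamard}
\frac d{d\lambda}\log\cP_n=-\oint v\mathcal K,\qquad \mathcal K(s)=\sum_j|f_j(s,0)|^2,
\end{equation}
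where the $f_j$ represent a basis of $H$ that is orthonormal in $A^2(X)$. From now on we use the second gauge, and write
\[
\Pi=\Pi_{x_n},\qquad P=I-\Pi,\qquad Y=\sigma^{-1/2}\Big(2(\Sigma-n\sigma)-k+\frac2\sigma-2D\Big)\sigma^{-1/2}.
\]
The coefficients of $Y$, and hence the kernel of $PY\Pi$, are bounded in $C^\infty$.

\begin{lemma}\label{dens}
Uniformly on $\Gamma$,
\[
2\pi\mathcal K=\mathcal V+Z\Big(\frac2\sigma-k\Big)+k^2\Big(c_*\log(\sigma\sqrt n)+c_{**}-\frac12\Big)-2\pi\sigma\re(PY\Pi)(s,s)+\bigO(n^{-1/2}).
\]
\end{lemma}
\begin{proof}
\emph{Step 1: splitting the symbol.} Let $\tN=\sigma^{-1/2}N_X\sigma^{-1/2}$ and fix $0<\delta<\frac14\min\sigma$. Using a smooth cutoff in $\eta/n$, write $q=q_++q_-$, with $q_+$ supported in $\eta\ge-2\delta n$ and $q_-$ in $\eta\le-\delta n$. Up to a negligible operator, this splits $\tN$ as $\tN_++\tN_-$.

For $\xi\le0$ and $\eta\ge-2\delta n$ we have $\Sigma+\eta-\xi\ge c(n+|\xi|+|\eta|)$. Up to a smooth kernel, $P$ is the projection onto negative frequencies $\xi$. Repeated integration by parts therefore shows that $\tN_+P$ and $P\tN_+$ are negligible.

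Since $\partial_\eta^mq_-=\bigO((n+|\eta|)^{1-m})$, the operator $\Op(q_-)$ is semiclassical with parameter $1/n$. Its symbol in the second gauge is
\begin{equation}\label{conj}
\tilde q(s,\xi)\sim\sum_{m\ge0}\mathsf a_m(s)\,\partial_\eta^mq_-\big(s,\xi-\Sigma(s)\big),\qquad
\mathsf a_m=\frac1{m!}D_y^m\,e^{-i\int_s^y(\Sigma-\Sigma(s))}\Big|_{y=s}.
\end{equation}
Here $\mathsf a_0=1$, $\mathsf a_1=0$, $\mathsf a_2=\frac i2\Sigma_s$ and $\mathsf a_m=\bigO(n^{\lfloor m/2\rfloor})$. For $-Cn\le\eta\le-2\delta n$, Lemma \ref{symbol} gives
\begin{equation}\label{qlow}
q_-=-2\eta-k+\frac{2n}{|\eta|}+\bigO(n^{-1}),
\end{equation}
and each $\eta$-derivative improves the error by a factor $1/n$. Consequently
\begin{equation}\label{lin}
\tilde q(s,\xi)=2(\Sigma-\xi)-k+\frac2\sigma+\bigO\big(\langle\xi\rangle^2/n\big)
\end{equation}
for all $\xi$, and likewise for all $s$-derivatives. (For $|\xi|\ge\delta n$ this holds because every term is $\bigO(|\xi|)$.) The Fourier matrix elements of the remainder in \eqref{lin} are $\bigO(n^{-1}\langle\xi\rangle^2\langle\xi-\xi'\rangle^{-\infty})$. Since $P\Pi=0$, we obtain
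\begin{equation}\label{hankel}
P\tN\Pi=PY\Pi+\bigO(n^{-1})\qquad\text{as kernels in }C^\infty .
\end{equation}
Also, $\re\tilde q\ge c(n+|\xi|)$ for $\xi\le\delta n$. We can extend this bound to all $\xi$ by adding a Fourier multiplier supported in $\xi\ge\delta n/2$, whose product with $\sigma^{-1/2}P$ is negligible. G\aa rding's inequality then gives
\begin{equation}\label{coercive}
P\tN P\ge cnP .
\end{equation}

\emph{Step 2: removing the constraint.} A function $F\in A^2(X)$ belongs to $H$ if and only if $P\sigma^{-1/2}R_XF=0$. Necessity follows from \eqref{hardy}. Conversely, the condition implies $\oint_\Gamma F(z)(z-z_0)^{-1}dz=0$ for all $z_0\in X$, so the Cauchy integral of $F$ extends $F$ across $U$. Thus $R_X^*\sigma^{-1/2}PC^\infty$ is dense in $A^2(X)\ominus H$.

Let $\mathbf K$ be the operator with kernel $\sum_jf_j(s,0)\overline{f_j(s',0)}/\sqrt{\sigma(s)\sigma(s')}$. Then $\langle\mathbf Ky,y\rangle$ is the squared norm of the projection of $R_X^*\sigma^{-1/2}y$ onto $H$, that is,
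\[
\langle\mathbf Ky,y\rangle=\inf_{y'\in PC^\infty}\big\langle\tN(\Pi y+y'),\Pi y+y'\big\rangle .
\]
By \eqref{coercive}, $0\le\langle(\Pi\tN\Pi-\mathbf K)y,y\rangle\le(cn)^{-1}\|P\tN\Pi y\|^2$. These operators have smooth kernels, because $q$ decreases rapidly at $+\infty$. Letting $y$ tend to a point mass and using \eqref{hankel}, we get
\begin{equation}\label{Kdiag}
\mathcal K/\sigma=\re(\tN\Pi)(s,s)-\re(PY\Pi)(s,s)+\bigO(n^{-1}).
\end{equation}

\emph{Step 3: the diagonal of $\tN\Pi$.} Since $\tN_+P$ is negligible, Poisson summation gives
\[
2\pi\sigma(\tN_+\Pi)(s,s)=\int q_+\,d\eta+\bigO(n^{-\infty}).
\]
Next, $2\pi\sigma(\tN_-\Pi)(s,s)$ is obtained by applying $\Op(\tilde q)$ to a function of $y$ that, near $s$, equals
\[
\frac i{y-s+i0}+i\,\frac{\mathsf e(y)-1}{y-s},\qquad \mathsf e(y)=E(y,s)\sqrt{\sigma(s)/\sigma(y)},
\]
and evaluating at $y=s$. By pseudolocality, the values away from $s$ contribute $\bigO(n^{-\infty})$. The first summand contributes $\int_0^\infty\tilde q\,d\xi$. The second is smooth, so by \eqref{lin} it contributes $i\mathsf e'(s)(2\Sigma-k+2/\sigma)-\mathsf e''(s)+\bigO(n^{-1})$. By \eqref{JT},
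\[
\re\big(i\mathsf e'(s)\big)=J,\qquad -\re\mathsf e''(s)=J^2+2T-\tfrac14\ell_s^2+\tfrac12\ell_{ss}.
\]
Now integrate \eqref{conj} over $\xi>0$. For $m\ge2$, the $m$-th term gives $-\mathsf a_m\partial_\eta^{m-1}q_-(s,-\Sigma)$. By \eqref{qlow} this is $\bigO(n^{-1})$ if $m\ge3$. For $m=2$ its real part is $\bigO(n^{-1})$, because $\mathsf a_2$ is imaginary and $\im\partial_\eta q_-=\bigO(n^{-2})$ there. Altogether,
\[
2\pi\sigma\re(\tN\Pi)(s,s)=\re\int_{-\Sigma}^\infty q\,d\eta+J\Big(2\Sigma-k+\frac2\sigma\Big)+J^2+2T-\frac{\ell_s^2}4+\frac{\ell_{ss}}2+\bigO(n^{-1}).
\]
Finally, use Lemma \ref{symbol} with $M=3$, and \eqref{ints} with $y=\Sigma/\sqrt n$. Since $\Sigma=n\sigma+\bigO(1)$,
\begin{align*}
\re\int_{-\Sigma}^\infty q\,d\eta={}&\Sigma^2+n\log(2\pi n)+2n\ell+\frac{2\Sigma}\sigma-2n+\frac2{\sigma^2}-k\Sigma-\sqrt{2n}\,\gamma_1k-\frac{3k}\sigma\\
&+k^2\big(c_*\log(\sigma\sqrt n)+c_{**}\big)-\Big(2\gamma_2+\frac78\Big)K+\bigO(n^{-1/2}).
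\end{align*}
Substituting the last two formulas in \eqref{Kdiag} proves the lemma.
\end{proof}

The term with $PY\Pi$ is nonlocal and oscillates with $n$. The next lemma shows that its most complicated part is a total derivative.

\begin{lemma}\label{total}
There is a function $\mathsf F(\lambda,x)$, bounded uniformly in $\lambda$, $x$ and $n$, such that
\[
-2\pi\oint v\sigma\re(PY\Pi)(s,s)=\oint Z\Big(\dot\ell-v\Big(\frac2\sigma-k\Big)\Big)+\frac1n\frac d{d\lambda}\mathsf F(\lambda,x_n)+\bigO(n^{-1}).
\]
\end{lemma}
\begin{proof}
Let $h$ be the harmonic extension of $v\sigma$ to $U$, and $\tilde h$ its conjugate. Then $\partial_\lambda u=2h$. On $\Gamma$ we have $u_{tt}=2k\sigma-4$, and hence
\begin{equation}\label{sdot}
\dot\sigma=v(2-k\sigma)-h_t .
\end{equation}
The orthogonal projection onto $e^{-\epsilon h/2}\operatorname{ran}\Pi$ is
$e^{i\epsilon\tilde h/2}\,\Pi_{x_n+\epsilon x[h]}\,e^{-i\epsilon\tilde h/2}$, because $h+i\tilde h$ is holomorphic. Let primes denote derivatives of this family at $\epsilon=0$. The first description gives $\Pi'=-\frac12(Ph\Pi+\Pi hP)$. Since $Y$ is symmetric, the left side in the lemma equals $2\pi\Tr(Y\Pi')$. The second description and \eqref{JT} give
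\[
2\pi\Pi'(s,s')=J'-i(T'+JJ')d+\bigO(d^2),\qquad J'=-\tfrac12h_t+x[h]\cdot\nabla_xJ,\qquad T'=x[h]\cdot\nabla_xT .
\]
Therefore
\[
2\pi\Tr(Y\Pi')=2\oint\frac{(Z-n\sigma)J'+T'}\sigma=-\oint\frac{(Z-n\sigma)h_t}\sigma+2x[h]\cdot\nabla_x\mathsf F,
\]
where
\[
\mathsf F(\lambda,x)=\oint\frac1\sigma\Big(\Big(\frac{\psi_t-k}2+\frac1\sigma\Big)J+\frac{J^2}2+T\Big).
\]
By \eqref{sdot} and $\oint h_t=0$, the first term is the integral in the statement. The function $\mathsf F$ is periodic in $x$ and bounded with its derivatives, and $\dot x_n=2n\,x[h]+\bigO(1)$ by Lemma \ref{varPhi}. So the second term is $n^{-1}\frac d{d\lambda}\mathsf F(\lambda,x_n)+\bigO(n^{-1})$.
\end{proof}

\begin{proposition}\label{deform}
Uniformly in $\lambda\in[0,1]$, we have $\cE_n(U_\lambda)-\cE_n(U_0)=\bigO(n^{-1/2})$.
\end{proposition}
\begin{proof}
Combining \eqref{hadamard} with Lemmas \ref{varPhi}--\ref{total} and integrating, we find
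\[
\cE_n(U_\lambda)-\cE_n(U_0)=-\frac1{2\pi}\int_0^\lambda\!\!\oint vk^2\Big(c_*\log(\sigma\sqrt n)+c_{**}-\frac5{12}\Big)ds\,d\lambda'+\bigO(n^{-1/2}).
\]
Apply this to $\varphi=n|z|^2$ and the centered disks of radii $r\in[\frac14,\frac12]$. By Lemma \ref{local} and Remark \ref{radial}, the left side tends to $0$ along the integers. The right side is
$-\int_{1/4}^{1/2}\big(c_*\log(r\sqrt n)+c_{**}-\frac5{12}\big)\frac{dr}r+o(1)$. Hence $c_*=0$ and $c_{**}=\frac5{12}$. Since these constants are absolute, the proposition follows.
\end{proof}

\section{Proof of Theorem \ref{main}: the constant of integration}\label{sec:const}

\begin{lemma}\label{top}
There are absolute constants $\mathfrak c_0,\mathfrak c_1,\dots$ with the following property. For weights of either kind, if the components of $U$ have $p_1,p_2,\dots$ inner boundary curves, then
\[
\cE_n(U)=\sum_i\mathfrak c_{p_i}+\bigO(n^{-1/2}).
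\]
Moreover $\mathfrak c_0=\mathfrak c_1=0$.
\end{lemma}
\begin{proof}
First take the model weight $n|z|^2$ and a connected $U$. Clearly $\cP_n(rU)=\cP_{r^2n}(U)$. The same identity holds for $\Phi_n$, because dilation by $r$ multiplies $u$ by $r^2$, $\sigma$ by $r$ and $\det\Delta_U$ by $r^{-\chi/3}$. Proposition \ref{deform} thus gives $\cE_{n'}(U)-\cE_n(U)=\bigO(n^{-1/2})$ for $n\le n'\le4n$. Summing over the scales $4^jn$, we see that $\cE_n(U)$ converges, at the rate $\bigO(n^{-1/2})$. Smooth bounded domains with the same number $p$ of inner curves are isotopic. By Proposition \ref{deform}, the limit $\mathfrak c_p$ therefore depends only on $p$.

Now take a general weight and a component $U_i$. The flux of $\varphi/n$ out of the region enclosed by an inner curve of $U_i$ stays in a compact subset of $(0,\infty)$. In case (a) this is because it equals $4\pi$ times the $\mu$-measure of the region, up to $\bigO(1/n)$. We can therefore extend $\rho$ from a thin neighborhood of $\overline{U_i}$ to a function $\rho_i$, bounded in $C_c^\infty(\C)$, such that the integral of $4ne^{2\rho_i}$ over each of these regions equals the flux of $\varphi$. Let $\Delta\varphi_i=4ne^{2\rho_i}$. Then $\varphi-\varphi_i$ is harmonic near $\overline{U_i}$ with no periods, so Lemma \ref{local} applies.

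By Proposition \ref{deform}, we may next translate $U_i$ into a disk on which $\rho_i=0$. There Lemma \ref{local} replaces $\varphi_i$ by $n|z|^2$. This proves the first claim. The second follows from Remark \ref{radial}.
\end{proof}

\begin{lemma}\label{zero}
We have $\mathfrak c_m=0$ for all $m\ge2$.
\end{lemma}
\begin{proof}
Let $\D$ be the unit disk and $\mathsf D$ the closed disk of small radius $\epsilon$ centered at $\frac12$. Put $U=\D\setminus\mathsf D$ and $\widetilde U=\{z:z^m\in U\}$, so that $\widetilde U$ has $m$ inner curves. For a quantity $\mathsf f$ attached to a domain and a weight, we write
\[
[\mathsf f]=\mathsf f(\widetilde U;n|z|^2)-\mathsf f(\D;n|z|^2),\qquad [\mathsf f]_l=\mathsf f(U;\varphi_l)-\mathsf f(\D;\varphi_l),
\]
where $\varphi_l=n|z|^{2/m}+\big(2-\frac{2l+2}m\big)\log|z|$ for $0\le l<m$. Splitting entire functions into the orthogonal classes $z^lF(z^m)$ gives
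\[
[\log\cP_n]=\sum_l[\log\cP_n]_l .
\]
The ratio $\cP_n(U)/\cP_n(\D)$ is the determinant of the form $\int_{\C\setminus U}|F|^2e^{-\varphi_l}$ relative to $\int_{\C\setminus\D}|F|^2e^{-\varphi_l}$. It does not involve the weight inside $U$. So we may replace $|z|^{2/m}$ and $\log|z|$ in $\{|z|<\frac18\}$ by smooth functions, the first one strictly subharmonic. The $\varphi_l$ then become model weights, and Lemma \ref{top} gives
\begin{equation}\label{cm}
\mathfrak c_m=\lim_{n\to\infty}\Big(\sum_l[\Phi_n]_l-[\Phi_n]\Big).
\end{equation}
We examine the terms of \eqref{Phi} in turn. Below, $o_\epsilon(1)$ tends to $0$ when first $n\to\infty$ and then $\epsilon\to0$.

\emph{Area and boundary terms.} Away from the modified disk, $z\mapsto z^m$ is a local isometry. For $U$ or $\D$, let $\sigma_*$ be the function on the boundary whose pullback is the function $\sigma$ of $\widetilde U$ or $\D$. Harmonic extension commutes with pullback, so the function $\sigma_l$ of the weight $\varphi_l$ is $\sigma_*+\bigO(1/n)$ in $C^\infty$. Hence the terms of \eqref{Phi} involving $|U|$, $\chi$ and boundary integrals cancel in \eqref{cm}.

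\emph{The energy.} Replacing $\log\sigma_l$ by $\log\sigma_*$ in the boundary values of $\Psi$ changes $\mathcal I$ by $4n\oint(\sigma_l-\sigma_*)+\bigO(1/n)$. The number $2n\oint(\sigma_l-\sigma_*)$ is the total flux of the logarithmic term of $\varphi_l$, which is the same for $U$ and $\D$. We may therefore use $\ell=\log\sigma_*$ in $[\mathcal I]_l$. With $V=\varphi+\rho$, Green's formula gives
\[
\mathcal I=\int|\nabla\omega|^2-\int|\nabla V|^2-2\oint\ell\,V_t .
\]
Thus $[\mathcal I]_l$ involves $V$ only near $\mathsf D$ and $\partial\D$. There
\[
V=n|z|^{2/m}-\log m+e_l\log|z|,\qquad e_l=1-\frac{2l+1}m,\qquad \sum_le_l=0 .
\]
So $[\mathcal I]_l$ is a quadratic polynomial in $e_l$, with coefficients independent of $l$ and constant term $[\mathcal I]/m$. The linear terms cancel in the sum over $l$. The coefficient of $e_l^2$ is the Dirichlet integral of the function on $\D$ that is harmonic in $U$ and equals $\log|z|$ on $\mathsf D\cup\partial\D$. This is $o_\epsilon(1)$, because a point has zero capacity.

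\emph{The determinants.} Let $\mathsf D'$ be the open disk of radius $\frac14$ centered at $\frac12$. Up to sign,
\[
[\log\det\Delta]_l-\log\frac{\det\Delta_{\mathsf D'\setminus\mathsf D}}{\det\Delta_{\mathsf D'}}
\]
is the Brownian loop measure of the loops in $\D$ that meet both $\mathsf D$ and $\partial\mathsf D'$, see \cite[Section 2]{Dub}. This quantity is finite and conformally invariant. It decreases to $0$ with $\epsilon$, because points are polar. The same argument applies to $[\log\det\Delta]$, with the $m$ isometric preimages of $\mathsf D'$. Hence the determinants contribute $o_\epsilon(1)$ to \eqref{cm}.

\emph{The theta functions.} Comparison with annuli shows that the number $B$ of $U$, and the diagonal entries of the matrix $\widetilde B$ of $\widetilde U$, are asymptotic to $2\pi/\log(1/\epsilon)$. The other entries of $\widetilde B$ are negative, and each row sums to $B$ by pullback. Hence $\widetilde B=B(I+o_\epsilon(1))$.

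All entries of $x_n$ for $\widetilde U$ equal the number $x_*=x[n|z|^{2/m}+\log\sigma_*]$ computed on $U$. This is a strictly increasing affine function of $n$. Since $n$ is a real parameter, we may take the limit in \eqref{cm} along a sequence with $x_*\in\mathbb Z$. For $(U,\varphi_l)$ we have
\[
x_n=x_*+e_l\,x[\log|z|]+\bigO(1/n),\qquad x[\log|z|]=\bigO(B).
\]
By \eqref{poisson}, both $[\log\theta]$ and $\sum_l[\log\theta]_l$ equal $-\frac m2\log(B/2)+o_\epsilon(1)$.

Thus $\mathfrak c_m=o_\epsilon(1)$. Since $\mathfrak c_m$ does not depend on $\epsilon$, it vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Lemmas \ref{top} and \ref{zero} give $\cE_n(U)=\bigO(n^{-1/2})$ for the weight in \eqref{density}. This is \eqref{expansion}.
\end{proof}

\end{document}
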